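\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\APX}{\mathsf{APX}}
\newcommand{\at}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{\boldmath(#1) #2}}

\title{A $(6/5+\eps)$-Approximation for Two-Edge Connectivity\\ via Local Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The \emph{2-Edge-Connected Spanning Subgraph} problem (2ECSS) asks for a smallest set of edges of an undirected graph that keeps all vertices connected after the failure of any one edge. It is a basic problem of survivable network design, and it is APX-hard. The recent algorithms for 2ECSS compute a 2-edge-cover without short cycles and glue its components together. The best ratio reached in this way is $59/48+\eps\approx 1.229$.
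We give a deterministic polynomial-time $(6/5+\eps)$-approximation for every constant $\eps>0$. Our algorithm runs a local search on a relaxation in which only small vertex sets need two outgoing edges. The analysis compares a local optimum directly with an optimal solution.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an undirected graph with $n$ vertices. An edge set $H\subseteq E$ is \emph{2-edge-connected} (2EC) if $(V,H)$ is connected and has no bridge. In the \emph{2-Edge-Connected Spanning Subgraph} problem (2ECSS), $E$ is 2EC and we look for a 2EC edge set of minimum size $\opt=\opt(G)$. The problem generalizes Hamiltonian Cycle and is APX-hard~\cite{Fer,CL}. Every inclusion-minimal solution has at most $2n$ edges and $\opt\ge n$, so a $2$-approximation is immediate.

Khuller and Vishkin~\cite{KV} obtained the ratio $3/2$. It was lowered to $17/12$ by Cheriyan, Seb\H{o}, and Szigeti~\cite{CSS}, and then to $4/3$~\cite{SV,HVV}. Garg, Grandoni, and Jabal Ameli~\cite{GGA} broke the $4/3$ barrier. Triangle-free 2-matchings then led to the ratios $1.3+\eps$~\cite{KN23}, $5/4$~\cite{BGGHJL}, and $5/4-\eta$ for a small constant $\eta>0$~\cite{HLL}. Very recently, Noguchi and Terao~\cite{NT} gave a PTAS for 2-matchings without cycles of length at most four. They combine it with a preprint of Jabal Ameli~\cite{Ame} to obtain $59/48+\eps$, which is the best ratio we know of.

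\subsection{Our Results and Techniques}

We improve the ratio to $6/5+\eps$.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, 2ECSS admits a deterministic polynomial-time $(6/5+\eps)$-approximation algorithm.
\end{theorem}

We start from the PTAS of Bosch-Calvo, Grandoni, Kobayashi, and Noguchi~\cite{BGKN} for weighted triangle-free 2-matching. There, feasibility is described by obstructions of constant size. A local search is analyzed by rewriting the current and the optimal solution until they are easy to compare, finding a short improving exchange, and translating it back. We apply this scheme to 2ECSS itself, and not to its 2-matching subroutine. For this we need a local substitute for 2-edge-connectivity.

Fix an integer $k\ge 11$, and set
\[
m:=2k^2,\qquad L:=km .
\]
Write $d_F(S)$ for the number of edges of $F$ that leave a vertex set $S$. We say that $F$ \emph{violates} a nonempty set $S$ if
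\[
d_F(S)\le 1\text{ and }|S|\le L,\qquad\text{or}\qquad d_F(S)=0\text{ and }|S|\le 2L .
\]
An edge set is \emph{admissible} if it violates no set. For $n>2L$, every 2EC edge set is admissible.

Conversely, an admissible set can be made 2EC at little cost unless $G$ has a small separator. Let $N(S)$ be the set of vertices outside $S$ with a neighbor in $S$. We call $G$ \emph{reducible} if $V$ has a partition $(S,T)$ such that $G[S]$ and $G[T]$ are connected, $|S|,|T|\ge m$, and $|N(S)|\le k$. Otherwise $G$ is \emph{irreducible}. Section~\ref{sec:reduction} shows that it suffices to treat irreducible graphs. On those we run Algorithm~\ref{alg}, where $K$ is the constant of Theorem~\ref{thm:key}.

\begin{algorithm}
\caption{Local Search for 2ECSS.\\
\textbf{Input:} An irreducible 2EC graph $G$ with $n>2L$.\\
\textbf{Output:} A 2EC edge set $\APX$ with $|\APX|\le(6/5+9/k)\,\opt$.}\label{alg}
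\begin{algorithmic}[1]
\State $\APX\gets$ an inclusion-minimal 2EC edge set
\While{some admissible $H$ has $|H|<|\APX|$ and $|H\Delta\APX|\le K$}
\State $\APX\gets H$
\EndWhile
\State add edges to $\APX$ according to Lemma~\ref{lem:repair} with $\lambda=n/2$
\State \textbf{return} $\APX$
\end{algorithmic}
\end{algorithm}

The guarantee rests on the following statement.

\begin{theorem}\label{thm:key}
There is a constant $K$, depending only on $k$, with the following property. Let $G$ be an irreducible 2EC graph with $n>2L$, and let $H$ be admissible with $\frac65\opt+6n/k<|H|\le 2n$. Then some admissible $H'$ satisfies $|H'|<|H|$ and $|H\Delta H'|\le K$.
\end{theorem}

The proof has two parts. In Section~\ref{sec:stable} we rewrite $H$, without changing its size, so that it gets closer to an optimal solution $O$. Any small improvement of the resulting set $B$ translates back to $H$. In Sections~\ref{sec:block} and~\ref{sec:final} we count. Call $d_B(v)-d_O(v)$ the \emph{excess} of a vertex $v$, so that the total excess is $2(|B|-|O|)$. We cut the graph into small regions. Each unit of excess is paid for by two edges of $O$ inside a region and by half of an edge of $O$ leaving it. Up to small errors this gives $|O|\ge 5(|B|-|O|)$. To see where the constant comes from, let $B$ contain a 5-cycle that it enters and leaves at two non-adjacent vertices. The cycle has excess $2$, while $O$ may use just four edges inside it and two edges leaving it.

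The constant $K$ is very large, and we make no attempt to optimize it. Our proof does not cover edge costs or vertex connectivity.

\subsection{Related Work}

Maximum triangle-free 2-matchings can be computed exactly by an intricate algorithm of Hartvigsen~\cite{Har}. Local search gives a much simpler PTAS~\cite{BGA,KN25}, and this was extended to weights in~\cite{BGKN} and to forbidden 4-cycles in~\cite{NT}. The problem becomes NP-hard once 5-cycles are forbidden as well (Papadimitriou; see~\cite{CP}). Our analysis uses no lower bound of this kind.

Several of our ingredients have predecessors. Noguchi and Terao~\cite{NT} move a 2-matching towards the optimum in a bounded number of parallel rounds, guided by a potential, and then undo the rounds one at a time. Section~\ref{sec:stable} adapts their argument, with a different potential and an extra step for vertices of large degree. Splitting along small vertex cuts and covering bridges are standard steps in~\cite{GGA,BGGHJL,HLL}. The nested blocks and ears of Section~\ref{sec:block} are a local form of the cactus of minimum cuts~\cite{DKL}, and our rotation is that of P\'osa~\cite{Pos}.

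For the 2-vertex-connected version, the results of~\cite{Ame,NT} give the ratio $9/7+\eps$. With edge costs, 2ECSS has a $2$-approximation~\cite{KV}, which was recently improved for costs of bounded aspect ratio~\cite{HK}. For the directed analogue of 2ECSS, a ratio slightly below $3/2$ was obtained in~\cite{HY}.

\subsection{Preliminaries}

Graphs may have parallel edges. We discard self-loops and keep at most two copies of each edge, also after contractions. This does not change $\opt$. A graph with one vertex counts as 2EC.

For $F\subseteq E$ and $S\subseteq V$, let $F[S]$ be the set of edges of $F$ inside $S$, let $\delta_F(S)$ be the set of those leaving $S$, and put $F\at S:=F[S]\cup\delta_F(S)$. An edge \emph{meets} $S$ if it has an endpoint in $S$. The \emph{classes} of $F$ are the vertex sets of the components that remain after deleting all bridges from $(V,F)$. They are the nodes of the \emph{bridge forest}, whose edges are the bridges. A \emph{leaf} is a class incident with at most one bridge.

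\begin{observation}\label{obs:viol}
If $F$ violates $S$, then it violates the vertex set of each component of $(S,F[S])$. Every nonempty set $S$ with $d_F(S)\le1$ contains a leaf. Hence $F$ is admissible if and only if every leaf has more than $L$ vertices and every component has more than $2L$ vertices.
\end{observation}
\begin{proof}
Passing to a component of $(S,F[S])$ increases neither $|S|$ nor $d_F(S)$. A connected set with $d_F\le1$ is a component of $F$ or one side of a bridge, and so it contains a leaf.
\end{proof}

Let $B$ be admissible. A set $R$ is \emph{tight} if $|R|\le L$ and $d_B(R)=2$. The two edges of $\delta_B(R)$ are its \emph{end edges}, and their endpoints outside $R$ are its \emph{bases}. A tight set is a \emph{lobe} if its bases coincide, and it is a \emph{block} if $(R,B[R])$ is 2EC.

\begin{observation}\label{obs:tight}
A tight set $R$ has a partition into blocks $X_1,\dots,X_q$ such that the edges of $B\at R$ not inside a block are $e_0,\dots,e_q$, where $e_i$ joins $X_i$ and $X_{i+1}$ for $0<i<q$, and the end edges $e_0$ and $e_q$ meet $X_1$ and $X_q$, respectively.
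\end{observation}
\begin{proof}
Consider the bridge forest of $(R,B[R])$. At least two edges of $B$ leave each of its classes. So a class with no bridge is met by both end edges, and a class with one bridge is met by at least one. There are only two end edges, so the forest is a path of the stated form.
\end{proof}

\section{Cut Reduction and Proof of Theorem~\ref{thm:main}}\label{sec:reduction}

We first dispose of reducible graphs.

\begin{lemma}\label{lem:red}
A polynomial-time $\alpha$-approximation for 2ECSS on irreducible graphs yields a polynomial-time $(\alpha+2/k)$-approximation on all graphs.
\end{lemma}
\begin{proof}
In a partition $(S,T)$ witnessing reducibility, $S$ is a component of $G-N(S)$. We can therefore find one, if it exists, by trying all sets of at most $k$ vertices. Put $C:=N(S)$. Let $G_1$ arise from $G$ by contracting $T$, and let $G_2$ arise by contracting $S\cup C$. Both graphs are 2EC, and their edge sets are disjoint subsets of $E$. An optimal solution for $G$ induces solutions for both, so $\opt(G_1)+\opt(G_2)\le\opt(G)$. Compute solutions $H_1$ and $H_2$ recursively.

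Every component of $(S\cup C,H_1)$ and of $(T,H_2)$ contains a vertex of $C$. Hence we can make the first graph connected with at most $k$ edges of $E\at S$, and the second with at most $k$ edges of $E[T]$. Let $H$ be the union of these two edge-disjoint graphs. A cut that separates two vertices of $C$ is crossed by both of them. Any other cut has a side $U$ disjoint from $C$. It is crossed twice by $H_1$ if $U\cap S\neq\emptyset$, and twice by $H_2$ otherwise. So $H$ is 2EC.

If $G_i$ has $n_i$ vertices, then $(n_1-1)+(n_2-1)\le n-1$ and $n_i-1\ge m-k\ge k^2$. The recursion thus makes at most $n/k^2$ splits, and it adds at most $2n/k\le 2\opt/k$ edges in total.
\end{proof}

In an irreducible graph, leaves can be enlarged cheaply.

\begin{lemma}\label{lem:repair}
Let $G$ be 2EC and irreducible with $n>2L$, and let $\lambda\le n/2$. Suppose that at most $t$ leaves of $F\subseteq E$ have at most $\lambda$ vertices. Then in polynomial time we can add at most
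\[
t(m+4)+\min\{t\lambda,n\}/k
\]
edges to $F$ so that every leaf has more than $\lambda$ vertices.
\end{lemma}
\begin{proof}
We first note that
\begin{equation}\label{eq:exp}
|N(S)|>k\quad\text{whenever $G[S]$ is connected and $m\le|S|\le n/2$.}
\end{equation}
Otherwise $G-S$ has at most $k$ components, and one of them, $T$, has at least $n/(2k)\ge m$ vertices. The partition $(V\setminus T,T)$ then shows that $G$ is reducible.

Call a leaf \emph{small} if it has at most $\lambda$ vertices. While there is a small leaf $S$, walk from $S$ in the bridge forest through classes of degree exactly $2$ for as long as possible. The union of these degree-$2$ classes is the \emph{stalk} of $S$; it may be empty. If an edge of $E\setminus F$ joins $S$ to a vertex outside $S$ and its stalk, add it and call this a \emph{jump}. Otherwise add an edge of $E\setminus F$ from $S$ that reaches as far along the stalk as possible, and call this an \emph{extension}. Such an edge exists since $d_E(S)\ge2>d_F(S)$. An extension replaces $S$ by a leaf containing $S\cup N(S)$.

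Give a small leaf weight $3$ if it has no bridge and weight $2$ otherwise. Extensions do not increase the total weight, and jumps decrease it, as follows. A jump to another component gives $S$ one more bridge. A jump within the component merges a path of the bridge forest into one class. Either this path joins two leaves, or it contains a class of degree at least $3$ and the merged class is not a leaf. In all cases the weight drops, so there are at most $3t$ jumps.

By Observation~\ref{obs:viol}, each small leaf after an addition contains a small leaf from before it. So the sums of $\max\{m-|S|,0\}$ and of $\lambda+k-|S|$ over all small leaves $S$ never increase. An extension with $|S|<m$ decreases the first sum, so there are at most $tm$ of these. By~\eqref{eq:exp}, an extension with $|S|\ge m$ absorbs more than $k$ vertices. It decreases the second sum by at least $k$. It also decreases by at least $k$ the sum of $\min\{|X|,k\}$ over all classes $X$, which is at most $n$ and never increases. So there are at most $t+\min\{t\lambda,n\}/k$ such extensions.
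\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps\le1$. Let $k:=\lceil 11/\eps\rceil$. By Lemma~\ref{lem:red}, it suffices to reach the ratio $6/5+9/k$ on irreducible graphs. If $n\le2L$ we use brute force, and otherwise we use Algorithm~\ref{alg}.

The loop runs at most $2n$ times, and each iteration takes time $n^{O(K)}$. By Theorem~\ref{thm:key} it ends with an admissible set of at most $\frac65\opt+6n/k$ edges. This set has at most $n/L$ leaves, so Lemma~\ref{lem:repair} adds at most $(m+4)n/L+n/k\le 3n/k$ edges. Afterwards every leaf has more than $n/2$ vertices. Hence there is only one leaf, which means that $\APX$ is 2EC. The ratio follows from $n\le\opt$.
\end{proof}

It remains to prove Theorem~\ref{thm:key}. From now on, $G$ is as in that theorem and $O$ is a fixed optimal solution.

\section{Reduction to Stable Solutions}\label{sec:stable}

Let $B$ be admissible. An \emph{improvement} of $B$ is an admissible set $B'$ with $|B'|<|B|$ and $|B\setminus B'|\le20L^2$. A \emph{shift} at a tight set $R$ deletes one or two edges of $B\at R$ and adds equally many edges of $O\at R\setminus B$, in such a way that the result $B'$ is admissible and one of the following holds:
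\begin{enumerate}
\item[(S1)] $|B'\cap O|>|B\cap O|$;
\item[(S2)] $|B'\cap O|=|B\cap O|$, the set $R$ is a lobe of $B$ but not of $B'$, and every lobe of $B'$ that is not a lobe of $B$ is a subset of $R$.
\end{enumerate}
Given $W\subseteq B$, a vertex set is \emph{clean} if no edge of $W$ meets it. We call $B$ \emph{stable} if there is a set $W\subseteq B$ with $|W|\le n/L^3$ such that every improvement deletes an edge of $W$ and there is no shift at a clean tight set.

Theorem~\ref{thm:key} follows at once from the next two statements.

\begin{theorem}\label{thm:stable}
Every stable admissible set $B$ satisfies $|B|\le\frac65|O|+6n/k$.
\end{theorem}

\begin{lemma}\label{lem:stable}
There is a constant $K$, depending only on $k$, with the following property. Let $H$ be admissible with $|H|\le2n$, and suppose that no admissible $H'$ satisfies $|H'|<|H|$ and $|H\Delta H'|\le K$. Then there is a stable admissible set $B$ with $|B|=|H|$.
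\end{lemma}
\begin{proof}
In this proof, \emph{bounded} means at most some function of $k$. Let $A:=H\cup O$, so $|A|\le4n$.

\step{1}{Vertices of large degree.}
Let $c:=(4L+1)^{2L}$, and let $Z$ be the set of vertices of degree more than $16cL^3$ in $A$. Then $|Z|\le n/(2cL^3)$. For every vertex $u$, fix a set $E_u$ of $\min\{d_H(u),4L\}$ edges of $H$ at $u$. A walk is \emph{outward} if, whenever it leaves a vertex $u$, it uses an edge of $E_u$. Let $F$ consist of the edges on outward walks of length at most $2L$ that start in $Z$. Then $|F|\le c|Z|\le n/(2L^3)$, and $F$ meets every vertex of $Z$.

We claim that $F$ violates no set $S$ that contains a vertex $z\in Z$. We may assume $|S|\le2L$. Let $S'$ be the set of vertices reached from $z$ by outward walks inside $S$. For $u\in S'$ we have $E_u\subseteq F$, and each edge of $E_u$ either lies inside $S'$ or leaves $S$. If $|E_u|=4L$ for some $u\in S'$, then at most $2(2L-1)$ of these edges lie inside $S'$, so $d_F(S)\ge2$. Otherwise $E_u=\delta_H(u)$ for all $u\in S'$, so $d_F(S)\ge d_H(S')$. As $H$ does not violate $S'\subseteq S$, the claim follows.

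A \emph{test set} is a nonempty set of at most $2L$ vertices of $V\setminus Z$ that induces a connected subgraph of $A$. Each vertex lies in a bounded number of test sets, and each test set is met by a bounded number of edges of $A$. By the claim and Observation~\ref{obs:viol}, a set $M$ with $F\subseteq M\subseteq A$ is admissible if and only if it violates no test set.

\step{2}{Moving towards $O$.}
We construct admissible sets $H=B_0,B_1,\dots$, all of the same size and with $F\subseteq B_i\subseteq A$. Call a tight set \emph{active} if $F$ does not meet it and there is a shift at it. Active sets are test sets, by Observation~\ref{obs:tight}.

For admissible $B\subseteq A$, let $\Psi(B)$ be the sum of $2^{L|T|}$ over the lobes $T$ of $B$ that are disjoint from $Z$. These lobes are test sets, and whether $T$ is a lobe depends only on $B\at T$. A shift changes at most four edges, so it changes $\Psi$ by less than some bounded integer $\Lambda$. Put
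\[
\Phi(B):=\Lambda\,|B\setminus O|+\Psi(B).
\]
Then $\Phi(H)/n$ is bounded. A shift at an active set $R$ decreases $\Phi$ by at least $1$. This is clear for (S1). For (S2), the term $2^{L|R|}$ disappears, and fewer than $2^L$ new terms appear, each at most $2^{L(|R|-1)}$.

Two test sets $R$ and $R'$ \emph{interfere} if some test set is met both by $A\at R$ and by $A\at{R'}$. Every test set interferes with a bounded number of test sets, including itself. Choose $\eta>0$, depending only on $k$, with the following property: for any family of at most $\eta n$ test sets, at most $n/(2L^3)$ edges of $A$ meet a test set that interferes with a member of the family.

Given $B_{i-1}$, take a maximal family of pairwise non-interfering active sets. If it has more than $\eta n$ members, choose one shift at each member and perform all of them. This is round $i$, and its result is $B_i$. The shifts of a round change disjoint sets of edges, and each test set is met by the changed edges of at most one of them. Two facts follow. First, performing any subset of these shifts on $B_{i-1}$ gives an admissible set that contains $F$. Second, their effects on $\Phi$ add up, so $\Phi(B_i)<\Phi(B_{i-1})-\eta n$.

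Thus after a bounded number $r$ of rounds, the maximal family has at most $\eta n$ members. Let $B:=B_r$. Let $W$ consist of $F$ and of all edges of $B$ that meet a test set interfering with a member of this last family. Then $|W|\le n/L^3$. A clean tight set with a shift would be active and would interfere with no member of the family, contradicting maximality.

\step{3}{Translating an improvement back.}
Suppose that an improvement $B'$ of $B$ deletes no edge of $W$. Then $Y_r:=B\Delta B'$ has at most $40L^2$ edges and is disjoint from $F$. It may contain edges outside $A$. Define \emph{extended} test sets in the same way as test sets, with $A\cup Y_r$ in place of $A$ and with the same $Z$. The last paragraph of step~(1) remains valid for them.

For $i=r,\dots,0$ we construct a set $Y_i\subseteq(A\cup Y_r)\setminus F$ of bounded size such that $B_i\Delta Y_i$ is admissible and has $|B'|$ edges. Let $Y_i$ be given, with $i\ge1$. Call a shift of round $i$ \emph{near} if one of the edges it changes lies in $Y_i$, or meets an extended test set that $Y_i$ also meets. The number of near shifts is at most a bounded multiple of $|Y_i|$. Let $P$ be the set of edges they change, and put
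\[
Y_{i-1}:=Y_i\Delta P,\qquad M:=B_{i-1}\Delta Y_{i-1}.
\]
The sets $M$ and $B_i\Delta Y_i$ differ exactly by the remaining shifts of round $i$. These avoid $Y_i$ and preserve the size, so $|M|=|B'|$. Now let $S$ be an extended test set. If $Y_i$ meets $S$, then $M$ agrees with $B_i\Delta Y_i$ on the edges meeting $S$. Otherwise it agrees there with $B_{i-1}\Delta P$. Both sets are admissible, and $F\subseteq M$, so $M$ is admissible.

In the end, $H\Delta Y_0$ is admissible and smaller than $H$, and $|Y_0|$ is bounded. Taking this bound as $K$ contradicts the assumption on $H$. Hence $B$ is stable.
\end{proof}

\section{Case of a Single Block}\label{sec:block}

For the rest of the paper, $B$ is a stable admissible set and $W$ is as in the definition of stability. The \emph{excess} of $S\subseteq V$ is
\[
\tau(S):=\sum_{v\in S}\bigl(d_B(v)-d_O(v)\bigr).
\]
The goal of this section is Lemma~\ref{lem:block}, which pays for the excess of a block with edges of $O$ inside it. We use repeatedly that $d_O(S)\ge2$ for $\emptyset\ne S\subsetneq V$.

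\begin{observation}\label{obs:delete}
If $e\in B$ is not a bridge and is not an end edge of any tight set, then $e\in W$.
\end{observation}
\begin{proof}
If $B-e$ violates $S$, then $e\in\delta_B(S)$. Since $e$ is not a bridge, $d_B(S)\ge2$, and so $S$ is tight. No such $S$ exists, hence $B-e$ is an improvement.
\end{proof}

\begin{observation}\label{obs:nest}
If a tight set $T$ intersects a block $X$, then $X\subseteq T$ or $T\subseteq X$.
\end{observation}
\begin{proof}
Suppose not. As $B[X]$ is 2EC, both edges of $\delta_B(T)$ lie inside $X$. At least two edges leave $T\setminus X$, and they must end in $T\cap X$. So they are the two edges of $\delta_B(X)$. Then $d_B(T\cup X)=0$ and $|T\cup X|\le2L$, a contradiction.
\end{proof}

An \emph{ear} is a tight set $R$ such that
\begin{enumerate}
\item[(E1)] no tight set disjoint from $R$ contains a base of $R$, and
\item[(E2)] the bases of $R$ coincide or are joined by a path of $B$ that avoids $R$.
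\end{enumerate}
By (E2) and Observation~\ref{obs:tight}, an ear and its bases lie in one class of $B$. The next lemma says when an ear can be rewired.

\begin{lemma}\label{lem:rewire}
Let $R$ be an ear, and let $Y\subseteq E\at R$ satisfy $d_Y(T)\ge2$ for every nonempty $T\subseteq R$. Then $B':=(B\setminus B\at R)\cup Y$ is admissible in each of the following cases:
\begin{enumerate}
\item[(a)] $Y$ contains a spanning tree of $R\cup\{v\}$ for some base $v$;
\item[(b)] $R$ lies neither in a component of $B$ with at most $3L$ vertices nor in a leaf of $B$ with at most $2L$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $B'$ violates $S$. Put $B^-:=B\setminus B\at R$ and $S^-:=S\setminus R$. Then $S^-\neq\emptyset$ by the assumption on $Y$, and $d_{B^-}(S^-)\le d_{B'}(S)$.

If $S^-$ contains no base, then $B$ violates $S^-$, which is impossible. If $S^-$ separates the two bases, then (E2) forces $d_{B^-}(S^-)=d_{B'}(S)=1$. In that case $|S|\le L$ and $d_B(S^-)=2$, contradicting (E1). So $S^-$ contains both bases, and
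\[
d_B(S\cup R)=d_{B^-}(S^-)\le d_{B'}(S)\le1 .
\]
Since $B$ does not violate $S$, we get $R\not\subseteq S$.

In case (a), an edge of $Y$ now leaves $S$. Hence $d_{B'}(S)=1$, $|S|\le L$, and $d_B(S\cup R)=0$. As $|S\cup R|\le2L$, this is a contradiction.

Consider case (b). If $d_B(S\cup R)=0$, then the component containing $R$ has at most $3L$ vertices. Otherwise $d_{B'}(S)=1$, so $|S|\le L$, and $S\cup R$ contains a leaf of $B$. This leaf has more than $L$ and at most $2L$ vertices. It therefore intersects $R$, and so it contains $R$. Both outcomes are excluded.
\end{proof}

Let $j(R)\in\{0,1,2\}$ be the number of end edges of a tight set $R$ that are not in $O$. We call a lobe $R$ \emph{closed} if all edges of $\delta_O(R)$ end in its base, and \emph{open} otherwise.

\begin{lemma}\label{lem:trap}
Let $R$ be a clean ear, partitioned into blocks $X_1,\dots,X_q$ as in Observation~\ref{obs:tight}.
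\begin{enumerate}
\item[(a)] At least $2j(R)$ edges of $O$ join different blocks $X_i$.
\item[(b)] If $R$ is an open lobe with base $v$, then at least four edges of $O$ join different sets among $\{v\},X_1,\dots,X_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two exchanges. Each adds an edge $f\in\delta_O(R)\setminus B$.
\begin{itemize}
\item A \emph{swap} is possible if $f$ meets $X_1$. It deletes $e_0$ and adds $f$.
\item A \emph{rotation} is possible if $q\ge3$, $f$ meets $X_{q-1}$, and some $h\in O$ joins $X_1$ and $X_q$. It deletes $e_0$ and $e_{q-1}$, and adds $h$ and $f$.
\end{itemize}
The mirror images of these exchanges start from $e_q$, and everything below applies to them as well.

\begin{claim}\label{clm:shift}
A swap or rotation is a shift if $e_0\notin O$. It is also a shift if $R$ is a lobe and $f$ does not end in its base.
\end{claim}
\begin{proof}
Let $B'$ be the result. In $B'$ the blocks again form a path, with $f$ leaving its first block and $e_q$ leaving its last. So $B'$ is admissible by Lemma~\ref{lem:rewire}(a). Only edges of $O$ are added, so $|B'\cap O|\ge|B\cap O|$, and the inequality is strict if $e_0\notin O$.

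Now let $R$ be a lobe of $B$ with base $v$, and let $f$ not end in $v$. Then $R$ is not a lobe of $B'$. Let $T\not\subseteq R$ be a lobe of $B'$. We show that $T$ is a lobe of $B$. Note that $R\cup\{v\}$ is connected in $B'$.

If no edge of $\delta_{B'}(T)$ meets $R$, then $R\cup\{v\}$ lies inside $T$ or outside $T$. Hence $\delta_B(T)=\delta_{B'}(T)$, as desired. Otherwise, at most one edge of $B\setminus B\at R$ leaves $T\setminus R$. Since $B$ does not violate $T\setminus R$, we have $v\in T$, and so $d_B(T\cup R)\le1$. By admissibility, $d_B(T\cup R)=1$ and $R\not\subseteq T$. Thus one edge of $\delta_{B'}(T)$ has its outer endpoint outside $R$. Another has its outer endpoint in $R$, because $v\in T$ and $R\not\subseteq T$. This is impossible for a lobe.
\end{proof}

As $R$ is clean, no shift at $R$ exists. Put $R^*:=R$ in part (a) and $R^*:=R\cup\{v\}$ in part (b). Call a block \emph{sealed} if every edge of $O$ leaving it ends in $R^*$.

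In part (a), suppose that $e_0\notin O$. By Claim~\ref{clm:shift}, no edge of $\delta_O(R)\setminus B$ meets $X_1$. Since $d_O(R)\ge2$ and $e_0\notin O$, the set $\delta_O(R)\setminus B$ is nonempty, so $q\ge2$. Hence $X_1$ is sealed, and $\delta_O(X_1)$ provides two edges. By symmetry this settles $j(R)\le1$. If $j(R)=2$, then both $X_1$ and $X_q$ are sealed. In part (b), they are both sealed by the second statement of Claim~\ref{clm:shift}.

In both remaining cases some block is not sealed, so $q\ge3$. If no edge of $O$ joins $X_1$ and $X_q$, then $\delta_O(X_1)\cup\delta_O(X_q)$ provides four edges. Otherwise $X_{q-1}$ is sealed as well, since there would be a rotation that is a shift if it were not. The number of edges of $O$ leaving at least one of these three blocks is
\[
\tfrac12\bigl(d_O(X_1)+d_O(X_{q-1})+d_O(X_q)+d_O(X_1\cup X_{q-1}\cup X_q)\bigr)\ge4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:block}
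Every clean block $X$ satisfies $|O[X]|\ge2\tau(X)$.
\end{lemma}
\begin{proof}
We use induction on $|X|$. If $|X|=1$, then $\tau(X)=2-d_O(X)\le0$. Let $|X|\ge2$.

\step{1}{The structure of $X$.}
Since $B[X]$ is 2EC, a tight proper subset of $X$ has both end edges in $B[X]$. In particular, $\delta_B(X)$ does not meet it. Suppose that two tight proper subsets $T,T'$ intersect or are joined by an edge of $B$. Then $T\cup T'\ne X$ and $d_B(T\cup T')\le2$, by submodularity in the first case and by direct counting in the second. So $T\cup T'$ is again a tight proper subset.

Hence the maximal tight proper subsets $R_1,\dots,R_p$ of $X$ are pairwise disjoint and non-adjacent in $B$. Their bases, and the endpoints in $X$ of the edges of $\delta_B(X)$, lie in
\[
Q:=X\setminus(R_1\cup\dots\cup R_p).
\]
By Observation~\ref{obs:nest}, a tight set that contains a vertex of $Q$ contains all of $X$. This gives (E1) for each $R_i$, and (E2) holds because $B[X]$ is 2EC. So every $R_i$ is a clean ear. Together with Observation~\ref{obs:delete}, it also shows that $B[Q]=\emptyset$.

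\step{2}{The excess of $Q$.}
Fix $v\in Q$. Let $a_v$ be the number of edges of $\delta_B(X)$ at $v$. Among the ears $R_i$, let $\ell_v$ and $\ell'_v$ be the numbers of open and of closed lobes with base $v$. Among the end edges at $v$ of the ears that are not lobes, let $c_v$ lie in $O$ and let $x_v$ lie outside $O$. Then
\[
d_B(v)=a_v+x_v+c_v+2\ell_v+2\ell'_v .
\]
Each closed lobe sends at least two edges of $O$ to $v$. The other edges of $O$ at $v$ are exactly those leaving the union of $\{v\}$ and these closed lobes. There are at least two of them, and they include the $c_v$ edges above. So $d_O(v)\ge2\ell'_v+\max\{2,c_v\}$, and
\[
\tau(v)\le x_v+2\ell_v+a_v+\min\{c_v,2\}-2 .
\]

\step{3}{Counting edges of $O$.}
Apply the induction hypothesis to the blocks of all the ears. This provides at least $2\tau(X\setminus Q)$ edges of $O$ inside those blocks. Lemma~\ref{lem:trap}(a), applied to the ears that are not lobes, provides $2\sum_v x_v$ edges. Lemma~\ref{lem:trap}(b) provides $4\sum_v\ell_v$ edges. Finally, there are the $\sum_v c_v$ end edges in $O$. All these edges are distinct and lie inside $X$. Therefore
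\[
|O[X]|-2\tau(X)\ \ge\ \sum_{v\in Q}\bigl(4-2a_v+c_v-2\min\{c_v,2\}\bigr).
\]
We have $\sum_v a_v=2$ and $c_v-2\min\{c_v,2\}\ge-2$. So the right-hand side is at least $2|Q|-4$, which suffices if $|Q|\ge2$. If $Q=\{v\}$, then every ear is a lobe. Then $c_v=0$ and $a_v=2$, and the right-hand side is $0$.
\end{proof}

Observation~\ref{obs:tight} and Lemmas~\ref{lem:trap}(a) and~\ref{lem:block} together give
\begin{equation}\label{eq:ear}
|O[R]|\ge2\bigl(\tau(R)+j(R)\bigr)\qquad\text{for every clean ear }R .
\end{equation}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:final}

By Observation~\ref{obs:nest}, the maximal blocks are pairwise disjoint. A vertex that lies in no block is a \emph{branch vertex}. By Observation~\ref{obs:tight}, it lies in no tight set. A \emph{chain} is the vertex set of a component of $(V,B)$ after deleting all branch vertices. It is a path or a cycle of maximal blocks, so zero or two edges of $B$ leave it. In the latter case, either both are bridges or neither is. A chain is \emph{regular} if it has at most $L$ vertices and no bridge leaves it, and \emph{irregular} otherwise. Every regular chain is an ear.

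For a branch vertex $v$, let $y(v)$ be the number of edges of $B$ at $v$ that are not end edges of regular chains. For other vertices let $y(v):=0$, and write $y(S):=\sum_{v\in S}y(v)$. Since $\tau(v)\le d_{B\setminus O}(v)$, every branch vertex satisfies
\begin{equation}\label{eq:branch}
\tau(v)\le y(v)+\bigl|\{e\in B\setminus O: e\text{ is an end edge at $v$ of a regular chain}\}\bigr| .
\end{equation}

\begin{claim}\label{clm:few}
There are at most $3n/L$ irregular chains, and $y(V)\le8n/L$.
\end{claim}
\begin{proof}
All leaves have more than $L$ vertices, so at most $n/L$ classes are incident with three or more bridges. A class with at most $L$ vertices and exactly two bridges is a block. Hence at most $2n/L$ classes contain a branch vertex. Consider the chains left by bridges and the bridges between branch vertices. These objects form a forest on those classes, so there are at most $2n/L$ of them. At most $n/L$ further chains have more than $L$ vertices. By Observation~\ref{obs:delete}, every edge of $B$ between branch vertices is a bridge or lies in $W$. Thus $y(V)\le2(3n/L+|W|)\le8n/L$.
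\end{proof}

A \emph{pocket} is a component of $B$ with at most $3L$ vertices, or a leaf with at most $2L$ vertices that lies in a larger component. Pockets are pairwise disjoint, and there are at most $n/L$ of them.

The bridge at a leaf $C$ ends, inside $C$, in a branch vertex. Indeed, a block containing this endpoint would be a proper subset of $C$, and it would be left by the bridge and by two edges of $B[C]$. So every chain lies in a pocket or is disjoint from all pockets. Moreover, a regular chain lies in a given pocket if and only if its bases do.

Cut each irregular chain outside the pockets into \emph{pieces} made of consecutive maximal blocks. We do this greedily, so that every piece has at most $2L$ vertices and all but one piece per chain have more than $L$. By Claim~\ref{clm:few} there are at most $4n/L$ pieces.

A \emph{region} is a pocket, a piece, or a regular chain outside the pockets. The regions partition $V$, except for the branch vertices outside the pockets. Every region $U$ has $|U|\le3L$ and $d_B(U)\le2$, so its degrees in $B$ sum to at most $18L^2$. Define
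\[
\omega(U):=|O[U]|+\tfrac12d_O(U),\qquad
\chi(U):=\begin{cases}\tau(U)&\text{if $U$ is a pocket or a piece,}\\ \tau(U)+j(U)&\text{otherwise.}\end{cases}
\]
Then $\sum_U\omega(U)\le|O|$, and by~\eqref{eq:branch},
\begin{equation}\label{eq:total}
\tau(V)\le\sum_U\chi(U)+y\Bigl(V\setminus\bigcup_UU\Bigr).
\end{equation}

We bound $\chi(U)$ by considering the set $B_U:=(B\setminus B\at U)\cup O\at U$. Counting degrees gives
\begin{equation}\label{eq:replace}
2\bigl(|B|-|B_U|\bigr)=\tau(U)+d_B(U)-d_O(U).
\end{equation}
There are three cases.

\step{1}{$U$ is a clean regular chain outside the pockets.}
By Lemma~\ref{lem:rewire}(b), $B_U$ is admissible. It arises by deleting at most $18L^2$ edges, none of them in $W$. So stability gives $|B_U|\ge|B|$, and~\eqref{eq:replace} gives $d_O(U)\ge\tau(U)+2$. With~\eqref{eq:ear} and $j(U)\le2$, we get
\[
\omega(U)\ge2\tau(U)+2j(U)+\tfrac12\tau(U)+1\ge\tfrac52\chi(U).
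\]

\step{2}{$U$ is a clean pocket or piece.}
We first show that
\begin{equation}\label{eq:inside}
2\tau(U)\le|O[U]|+2y(U).
\end{equation}
For a piece, this is Lemma~\ref{lem:block} summed over its maximal blocks. For a pocket, apply Lemma~\ref{lem:block} to the maximal blocks of its irregular chains, \eqref{eq:ear} to its regular chains, and \eqref{eq:branch} to its branch vertices.

Next we repair $B_U$. Let $D$ be the set of endpoints outside $U$ of the edges of $\delta_B(U)$, so $|D|\le2$. Every set $S$ violated by $B_U$ intersects $D$. Indeed, $S\not\subseteq U$ because $O$ is 2EC. If $S\cap D=\emptyset$, then $d_B(S\setminus U)\le d_{B_U}(S)$, and $B$ would violate $S\setminus U$.

Hence $B_U$ has at most two leaves with at most $L$ vertices. Lemma~\ref{lem:repair} with $t=2$ and $\lambda=L$ removes them by adding at most $4m+8$ edges. After this, every component has more than $L$ vertices, and at most two components have at most $2L$. Two more edges join these to other components. So $B_U$ becomes admissible after adding at most $4m+10\le5m$ edges.

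By stability, $|B_U|+5m\ge|B|$. Then \eqref{eq:replace} gives $\frac12\tau(U)\le\frac12d_O(U)+5m$. Adding~\eqref{eq:inside}, we obtain
\[
\tfrac52\chi(U)\le\omega(U)+2y(U)+5m .
\]

\step{3}{$U$ is not clean.}
There are at most $2|W|\le2n/L^3$ such regions, and each has $\chi(U)\le20L^2$. Together they contribute at most $100n/L$ to $\frac52\sum_U\chi(U)$.

\bigskip
Case (2) applies to at most $5n/L$ regions. Substituting the three bounds into~\eqref{eq:total} and using Claim~\ref{clm:few}, we find
\[
\tfrac52\tau(V)\le|O|+\tfrac52y(V)+\frac{25mn}{L}+\frac{100n}{L}
\le|O|+\frac{25n}{k}+\frac{120n}{L}\le|O|+\frac{26n}{k},
\]
where the last step uses $L=2k^3\ge120k$. Since $\tau(V)=2(|B|-|O|)$, this gives $|B|\le\frac65|O|+6n/k$. \qed

\begin{thebibliography}{99}
\small

\bibitem{BGGHJL} M.~Bosch-Calvo, M.~Garg, F.~Grandoni, F.~Hommelsheim, A.~Jabal Ameli, and A.~Lindermayr. A $5/4$-approximation for two-edge connectivity. In \emph{STOC}, pages 653--664, 2025.

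\bibitem{BGA} M.~Bosch-Calvo, F.~Grandoni, and A.~Jabal Ameli. A PTAS for triangle-free 2-matching. \emph{Mathematical Programming}, 2026. arXiv:2311.11869.

\bibitem{BGKN} M.~Bosch-Calvo, F.~Grandoni, Y.~Kobayashi, and T.~Noguchi. A PTAS for weighted triangle-free 2-matching. arXiv:2603.09144, 2026.

\bibitem{CSS} J.~Cheriyan, A.~Seb\H{o}, and Z.~Szigeti. Improving on the 1.5-approximation of a smallest 2-edge connected spanning subgraph. \emph{SIAM Journal on Discrete Mathematics}, 14(2), 2001.

\bibitem{CP} G.~Cornu\'ejols and W.~Pulleyblank. A matching problem with side conditions. \emph{Discrete Mathematics}, 29(2):135--159, 1980.

\bibitem{CL} A.~Czumaj and A.~Lingas. On approximability of the minimum-cost $k$-connected spanning subgraph problem. In \emph{SODA}, 1999.

\bibitem{DKL} E.~A. Dinits, A.~V. Karzanov, and M.~V. Lomonosov. On the structure of a family of minimal weighted cuts in a graph. In \emph{Studies in Discrete Optimization}, Nauka, 1976.

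\bibitem{Fer} C.~G. Fernandes. A better approximation ratio for the minimum size $k$-edge-connected spanning subgraph problem. \emph{Journal of Algorithms}, 28(1), 1998.

\bibitem{GGA} M.~Garg, F.~Grandoni, and A.~Jabal Ameli. Improved approximation for two-edge-connectivity. In \emph{SODA}, 2023.

\bibitem{HY} M.~Hajiaghayi and C.~Yun. Breaking the $3/2$ barrier for minimum strongly connected spanning subgraphs. arXiv:2611.35563, 2026.

\bibitem{Har} D.~Hartvigsen. Finding triangle-free 2-factors in general graphs. \emph{Journal of Graph Theory}, 106(3):581--662, 2024.

\bibitem{HK} F.~Hommelsheim and J.~Kollenberg. Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph. arXiv:2612.07810, 2026.

\bibitem{HLL} F.~Hommelsheim, A.~Lindermayr, and Z.~Liu. A better-than-$5/4$-approximation for two-edge connectivity. In \emph{SODA}, pages 1468--1520, 2026.

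\bibitem{HVV} C.~Hunkenschr\"oder, S.~Vempala, and A.~Vetta. A $4/3$-approximation algorithm for the minimum 2-edge connected subgraph problem. \emph{ACM Transactions on Algorithms}, 15(4), 2019.

\bibitem{Ame} A.~Jabal Ameli. Improved approximations for two-edge-connected and two-vertex-connected spanning subgraphs. Preprint, 2026. Cited as reported in~\cite{NT}.

\bibitem{KV} S.~Khuller and U.~Vishkin. Biconnectivity approximations and graph carvings. \emph{Journal of the ACM}, 41(2), 1994.

\bibitem{KN23} Y.~Kobayashi and T.~Noguchi. An approximation algorithm for two-edge-connected subgraph problem via triangle-free two-edge-cover. In \emph{ISAAC}, 2023.

\bibitem{KN25} Y.~Kobayashi and T.~Noguchi. Validating a PTAS for triangle-free 2-matching via a simple decomposition theorem. In \emph{SOSA}, pages 281--289, 2025.

\bibitem{NT} T.~Noguchi and T.~Terao. A simple PTAS for square-free 2-matching. arXiv:2612.02081, 2026.

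\bibitem{Pos} L.~P\'osa. Hamiltonian circuits in random graphs. \emph{Discrete Mathematics}, 14(4), 1976.

\bibitem{SV} A.~Seb\H{o} and J.~Vygen. Shorter tours by nicer ears: $7/5$-approximation for the graph-TSP, $3/2$ for the path version, and $4/3$ for two-edge-connected subgraphs. \emph{Combinatorica}, 34(5), 2014.

\end{thebibliography}

\end{document}
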